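\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def \Z {{\mathbb{Z}}}
\def \cay {{\rm Cay}}
\def \poly {{\rm poly}(k)}
\def \proof {\noindent{\bf Proof}\quad}
\def \qed {\hfill$\square$\par\medskip}

\title{\bf Hamilton decompositions of abelian Cayley graphs\\ of large valency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that there is an absolute constant $D_0$ such that every connected Cayley graph of valency
at least $D_0$ on a finite abelian group can be decomposed into Hamilton cycles, together with a
perfect matching if the valency is odd. Nothing is assumed about the order or the structure of the
group. This proves a 1984 conjecture of Alspach for all but finitely many valencies.
\end{abstract}

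\section{Introduction}

A {\em Hamilton decomposition} of a regular graph is a partition of its edge set into Hamilton
cycles and, if the valency is odd, one perfect matching. In 1984, Alspach \cite{Als} asked whether
every connected Cayley graph of even valency on a finite abelian group has such a decomposition.
The positive answer, usually stated for both parities, has become known as Alspach's conjecture.
An earlier problem of his, on decomposing complete graphs into cycles of arbitrary lengths, was
solved by Bryant, Horsley and Pettersson \cite{BHP}. Their proof depends on Hamilton
decompositions of Cayley graphs, and is arranged around the few cases of the conjecture that were
known.

We prove the conjecture for all abelian groups once the valency exceeds an absolute constant.

\begin{theorem}\label{main}
There is a constant $D_0$ such that every connected Cayley graph of valency at least $D_0$ on a
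finite abelian group has a Hamilton decomposition.
\end{theorem}

The order of the group may be arbitrarily large compared with the valency, and the generators may
have any orders. In particular, the theorem applies to every generating set of size at least $D_0$
in groups such as $\Z_2^n$, $\Z_3^n$ and $\Z_4^m\times\Z_n$. Our constant is very large, and the
valencies from $6$ to $D_0-1$ are not settled here. Commutativity cannot be dropped, since Bryant
and Dean \cite{BD} found connected Cayley graphs of arbitrarily large valency with no Hamilton
decomposition.

The conjecture was proved for valency $4$ by Bermond, Favaron and Mah\'eo \cite{BFM}, and valency
$5$ follows (see \cite{BHP}). For valency $6$ it is known for groups of odd order \cite{WLK} and
in various other cases \cite{Dea,FLL,Wes}. Results for unbounded valency have needed special
groups or special connection sets. They include products of cycles \cite{ABS,AS}, Paley graphs
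\cite{ABD}, groups of prime-squared order \cite{ABK}, and Liu's theorems on generating sets that
satisfy a minimality condition \cite{Liu1,Liu2}. Large dense graphs have Hamilton decompositions
if they are regular robust expanders \cite{KO}, or regular of valency at least half their order
\cite{CKLOT}. Approximate decompositions of sparse pseudorandom graphs are given in \cite{DKL},
and an analogue of the conjecture for infinite groups is studied in \cite{ELP}.

Let $\Gamma=\cay(A,S)$ be a connected Cayley graph of valency $D$ on a finite abelian group. We
say that a proper subgroup $B$ of $A$ is {\em tight} if
$$|B|\geq D/3\qquad\mbox{and}\qquad |B|\,|S\setminus B|<CD,$$
where $C$ is an absolute constant that is fixed in Lemma \ref{inner}. The product
$|B|\,|S\setminus B|$ counts the edges leaving a coset of $B$, and each Hamilton cycle needs two
of them. So a tight subgroup leaves little room, and in $K_n\square K_2$ it can leave none. The
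two cases require different arguments.

\begin{lemma}\label{nottight}
If $D$ is sufficiently large and there is no tight subgroup, then $\Gamma$ has a Hamilton
decomposition.
\end{lemma}

\proof See Section \ref{secnottight}. \qed

\begin{lemma}\label{tight}
If $D$ is sufficiently large and there is a tight subgroup, then $\Gamma$ has a Hamilton
decomposition.
\end{lemma}

\proof See Section \ref{sectight}. \qed

\noindent{\bf Proof of Theorem \ref{main}}\quad Take $D_0$ large enough for both Lemma
\ref{nottight} and Lemma \ref{tight}. \qed

We start from a $2$-factorisation and merge cycles by interchanging colours on $4$-cycles. This
technique goes back to \cite{AS,BFM,FLL,Liu1}, and is applied in large grids in \cite{ELP}. Its
drawback is that merging two cycles in one colour may split a cycle in another. Lemma \ref{free}
shows that two Hamilton cycles which locally form a grid can absorb this damage, however they are
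joined up elsewhere. Lemma \ref{slabs} shows that, whatever the orders of the generators, almost
all of $\Gamma$ splits into pieces of bounded valency that are locally three-dimensional grids.
The places at which to switch are then selected with a theorem of Aharoni and Berger \cite{AB}.

\section{Notation and quoted results}

Groups are finite, abelian and written additively. A connection set $\Sigma$ is symmetric (that
is, $\Sigma=-\Sigma$) and does not contain $0$. Its elements are called {\em generators}, and an
edge $\{x,x+s\}$ is an {\em $s$-edge}. The {\em displacement} of a walk is its last vertex minus
its first. We write $\partial X$ for the set of edges leaving a vertex set $X$.

We fix a sufficiently large even integer $k$, put $L=2^k$, and then take $D$ large in terms of
$k$. We write $\poly$ for a quantity bounded by $k^b$ for some absolute constant $b$, so that $L$
is much larger than every such quantity. The symbols $O(\cdot)$ and $o(\cdot)$ refer to
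$D\to\infty$ with $k$ fixed, and are uniform in $A$ and $S$.

A {\em colouring} is a decomposition of $\Gamma$ into $\lfloor D/2\rfloor$ $2$-factors and, if $D$
is odd, a perfect matching. Its members are called {\em colours}. A {\em square} is a $4$-cycle
$(x,x+s,x+s+u,x+u)$ with $s,u\in S$ and $u\neq\pm s$. If the edges of a square alternate between
two colours, then to {\em switch} on it is to interchange these colours on its edges. The result
is again a colouring.

Suppose we switch on $(x,y,y',x')$, where $xy$ and $x'y'$ belong to a $2$-factor whose cycles have
been oriented. These two edges {\em agree} if they are directed from $x$ to $y$ and from $x'$ to
$y'$, or both the other way, and otherwise they {\em disagree}. There are three possibilities.
\begin{itemize}
\item If the edges lie in different cycles, then these cycles are merged.
\item If they lie in one cycle and agree, then the cycle is replaced by a cycle on the same
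vertices. One of the two paths between the edges is reversed.
\item If they lie in one cycle and disagree, then the cycle splits into two cycles, one containing
each new edge.
\end{itemize}
Whenever the edges disagree, all the other edges of the $2$-factor can keep their directions.

We use Vizing's theorem, the inequalities of Chernoff and McDiarmid, the Lov\'asz Local Lemma, and
the following results.

\begin{theorem}[\cite{AS}, see also \cite{ABS}]\label{products}
Every Cartesian product of cycles has a Hamilton decomposition.
\end{theorem}

\begin{theorem}[\cite{AB}]\label{matroid}
Suppose the ground set of a matroid is the vertex set of a graph of maximum degree at most
$\Delta$, where $\Delta\geq1$. If the matroid has $2\Delta$ disjoint bases, then one of its bases
is an independent set of the graph.
\end{theorem}

\begin{lemma}\label{trees}
Suppose we are given a family of $4\Delta$-edge-connected multigraphs, and each of their edges
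conflicts with at most $\Delta$ other edges of the family. Then we can choose a spanning tree in
each multigraph so that no two chosen edges conflict.
\end{lemma}

\proof Each multigraph has $2\Delta$ edge-disjoint spanning trees \cite{NW,Tut}. Apply Theorem
\ref{matroid} to the direct sum of the cycle matroids. \qed

\begin{theorem}[\cite{LS}]\label{transversal}
For each $\varepsilon>0$ there is a $\gamma>0$ with the following property. Suppose the vertices
of a graph of maximum degree at most $\Delta$ are partitioned into parts of size at least
$(1+\varepsilon)\Delta$, and each vertex has at most $\gamma\Delta$ neighbours in each other part.
Then some independent set contains one vertex from each part.
\end{theorem}

The last result is a special case of the local lemma for permutations.

\begin{theorem}[\cite{LuS}, see also {\cite[Theorem 1.1]{HS}}]\label{perms}
Consider finitely many independent uniformly random bijections, and a family of events each of
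which prescribes at most two of their values. Suppose that, for each element of the domain or
range of each bijection, the probabilities of the events that mention it sum to at most $1/100$.
Then with positive probability none of the events occurs.
\end{theorem}

\section{Slabs, blocks and operations}

In this section we construct the initial colouring and describe the changes we shall make to it.

\subsection{The initial colouring}

\noindent{\bf Definition}\quad A {\em slab} consists of disjoint nonempty symmetric sets
$T_1,T_2,T_3\subseteq S$, each of size at most $2k$, and a $2$-factorisation of each
$\cay(A,T_i)$. The edges and colours of $\cay(A,T_i)$ are said to have {\em class} $i$. We require
the following, for all $i\neq j$.
\begin{itemize}
\item[(S1)] Each colour of class $i$ is invariant under translation by the elements of $T_j$.
\item[(S2)] The union of a colour of class $i$ with $\cay(A,T_j)$ has the cosets of
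$\langle T_i\cup T_j\rangle$ as its components.
\item[(S3)] If three walks of length less than $L$, one in each class, have displacements summing
to $0$, then none of them is a nontrivial non-backtracking walk in a single colour.
\end{itemize}

By (S1), three colours of different classes form a copy of the three-dimensional grid around any
vertex, with one colour in each direction. By (S3), every box of side less than $L$ in this grid
is embedded injectively. In particular, every cycle in a colour of a slab has length at least $L$.

\begin{lemma}\label{slabs}
There is an $n_0=n_0(k)$ such that every symmetric subset of $S$ with at least $n_0$ elements
contains a slab.
\end{lemma}

\proof Keep one generator from each pair $\{s,-s\}$. Put $n_1=2$ and $n_q=3k+q^{3k+1}n_{q-1}$ for
$2\leq q\leq L$.

\noindent{\bf Case 1}\quad Suppose that, for each $q\leq L$, each value of $qs$ is taken by fewer
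than $n_q$ generators. If $n_0$ is large, we can greedily choose $s_1,s_2,s_3$ satisfying no
nontrivial relation with coefficients in $[-L,L]$. Take $T_i=\{\pm s_i\}$.

\noindent{\bf Case 2}\quad Otherwise, let $q$ be least such that $n_q$ generators have a common
value $qs=z$. Then $q\geq2$. We choose $3k$ of these generators one at a time. Let $U$ be
generated by $z$ and those chosen so far. For $0<j<q$, the equation $qg=jz$ has at most $q^{3k}$
solutions $g\in U$, and so $js\in U$ for at most $q^{3k}n_{q-1}$ of our generators. Hence the next
generator can be chosen to have order $q$ modulo $U$. Modulo $\langle z\rangle$, the $3k$ chosen
generators form a basis of a group $\Z_q^{3k}$. Split them into three sets of size $k$, and add
their negatives to form $T_1,T_2,T_3$.

On each coset of $\langle T_1\cup T_2\cup T_3\rangle$, projection to the $i$th factor $\Z_q^k$
makes $\cay(A,T_i)$ a cover of a graph $Y$. If $q\geq3$, then $Y$ is a product of $k$ cycles. If
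$q=2$, then $Y$ is the $k$-cube when $z=0$, and the $k$-cube with every edge doubled when
$z\neq0$. The $k$-cube is a product of $4$-cycles, so in each case Theorem \ref{products}
decomposes $Y$ into Hamilton cycles, of length $q^k\geq L$. Take their preimages as the colours of
class $i$. Translation by $T_j$ does not affect the $i$th projection, which gives (S1). Also (S2)
holds because $z\in\langle T_j\rangle$. Finally, each walk in (S3) projects to a closed walk in
its copy of $Y$, and so (S3) holds. \qed

Let $S_0$ be a symmetric subset of $S$ with $|S_0|\geq0.9D$. Remove slabs from $S_0$ until fewer
than $n_0$ elements remain. Each remaining pair $\{t,-t\}$ of non-involutions generates a
$2$-factor. We pair off the remaining involutions, and each pair also generates a $2$-factor.
These $2$-factors are the {\em exceptional} colours. One involution may be left over, and it
generates the perfect matching. All these colours are called {\em inner}. If $S_0\neq S$, then the
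remaining edges are given {\em outer} colours in Section \ref{sectight}. The cycles of the initial
colouring are called {\em lines}. Later on, a path is {\em intact} if it lies in a line and none
of its edges has been recoloured.

We assign $K$ {\em private} slabs to each exceptional colour, using no slab twice. The value
$K=\poly$ is fixed in Lemma \ref{finish}. A {\em block} is an exceptional colour together with its
private slabs, or a slab which is not private, or the left-over involution. We identify a block
with its set of generators.

Each inner $2$-factor $c$ is given a generator $s_c$ and a subgroup $W_c$, as follows.
\begin{itemize}
\item If $c$ has class $i$ in a slab, its {\em partner class} is $j=3$ when $i\in\{1,2\}$, and
$j=1$ when $i=3$. We fix $s_c\in T_j$ and put $W_c=\langle T_i\cup T_j\rangle$.
\item If $c$ is exceptional, then $s_c$ is one of its own generators and $W_c$ is generated by its
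block.
\end{itemize}

Two vertices are {\em $r$-close} in a slab or block if they are joined by a walk made up of at
most $r$ paths, each of which has length at most $k^r$ and lies in one initial colour of that slab
or block. For fixed $r$, each vertex is $r$-close to $\poly$ others, and for a slab this bound
does not involve $K$. An $r$-close step followed by an $r'$-close step is $(r+r')$-close.

\subsection{Operations}

An {\em operation} is a sequence of switches applied to the initial colouring. It {\em touches} a
slab or block at $x$ if it recolours an edge at $x$ whose generator belongs to that slab or block.
Operations which recolour disjoint sets of edges can be carried out together. An operation is {\em
tidy} if it has the following properties.
\begin{itemize}
\item[(T1)] It touches each block in at most $50$ vertices.
\item[(T2)] After it has been carried out, every cycle in a colour of a slab contains an intact
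path of length $\lfloor L/10\rfloor$.
\item[(T3)] It removes at most four edges from each exceptional colour. If it removes more than
one edge from a line of such a colour, then either these edges are more than $L$ apart along the
line, or there are just two and it removes them by a single switch.
\end{itemize}
It is a {\em crossing} for $c$ between $x$ and $y$ if it gives colour $c$ to the edge $xy$, and
each of $x$ and $y$ is then an end of an intact path of colour $c$ which either has length
$\lfloor L/10\rfloor$ or spans its line.

Parallel edges of a slab need not have the same colour. The next lemma allows us to switch on them
regardless.

\begin{lemma}\label{dock}
Let $e$ and $e'$ be disjoint edges of the same class in a slab. There are two switches in the slab
after which $e$ and $e'$ have the same colour and, if $e$ and $e'$ are deleted, every cycle and
every maximal path in a colour of the slab contains an intact path of length $\lfloor
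L/10\rfloor$.
\end{lemma}

\proof Suppose the class is $1$, and fix colours $c_2$ and $c_3$ of classes $2$ and $3$. For some
$j\in\{2,3\}$, no path of colour $c_j$ and length less than $L$ joins $e$ to $e'$. Otherwise the
displacements of two such paths would differ by the displacement of a walk of class $1$ and length
at most $2$, contrary to (S3). We switch on a square formed by $e$ and an edge of colour $c_j$,
and likewise for $e'$. The squares are disjoint, $e$ and $e'$ receive colour $c_j$, and the four
edges removed from $c_j$ leave intact paths of length at least $L/2$ on both sides.

It remains to consider the initial colours of $e$ and $e'$. If these differ, then each undergoes a
single switch in its grid, and there is nothing to prove. If they are equal, then a cycle with no
long intact path can arise only if the two squares lie between the same two rows of the grid, at a
distance of at most $L/10$. There are two choices for the square at $e'$, one on each side of
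$e'$, and at most one of them is in this position. We take the other. \qed

Suppose the two generators of a square do not belong to the same slab or to the same colour. An
{\em exchange} on the square consists of giving each pair of opposite edges a common colour, and
then switching. A pair of edges in a slab is treated by Lemma \ref{dock}, and any other pair
already has a common colour. Thus an exchange is a tidy operation.

To {\em hand} an $s_c$-edge to a colour $c$ of a slab is to switch on a square formed by this edge
and an edge of colour $c$. The edge then has colour $c$. If $c$ is not in a slab, then its
$s_c$-edges have colour $c$ already, and handing does nothing.

The following lemma reduces our task to finding enough well-separated crossings.

\begin{lemma}\label{finish}
There are an absolute constant $r$ and a value $K=\poly$ such that the following holds. Suppose we
have carried out a family of tidy operations, no two of which touch a block at vertices that are
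$r$-close in that block. Suppose that, for each inner $2$-factor $c$, the crossings for $c$
connect the cosets of $W_c$. Then further switches, involving only inner colours, turn every inner
$2$-factor into a Hamilton cycle.
\end{lemma}

\proof See Sections \ref{secslab} and \ref{secexc}. \qed

\section{The case of no tight subgroup}\label{secnottight}

We prove Lemma \ref{nottight} in a more general form, Lemma \ref{inner}, which is also used when
there is a tight subgroup.

\subsection{Edge cuts}

The averaging over a ball in the next proof is the device of Coulhon and Saloff-Coste \cite{CS}.

\begin{lemma}\label{cuts}
Let $\gamma\geq1$ and let $\cay(G,\Sigma)$ have valency $d\geq100\gamma$. Suppose each proper
subgroup $G'$ of $G$ with $|G'|\geq d/2$ satisfies $|G'|\,|\Sigma\setminus G'|\geq2\gamma d$. If
$X$ and $G\setminus X$ both have more than $8\gamma$ elements, then $|\partial X|\geq\gamma d$.
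\end{lemma}

\proof Suppose $|\partial X|<\gamma d$, and let $f(g)=|(X+g)\setminus X|$. Then $f$ is even and
subadditive, and $\sum_{s\in\Sigma}f(s)=|\partial X|$. So the set $U=\{g:f(g)\leq2\gamma\}$ has at
least $d/2$ elements. Let $H=\langle U\rangle$, and let $U_j$ be the set of sums of $j$ elements
of $U$. Translates of $U$ centred at every third vertex of a geodesic are disjoint, and so
$|U_j|\geq\min(|H|,j|U|/3)$.

Each coset of $H$ is divided into two parts by $X$. Let $Y$ be the union of the smaller parts, let
$y$ be the largest size of a smaller part, and let $j=\lceil6y/|U|\rceil$. Then $|U_j|\geq2y$, so
the average of $f$ over $U_j$ is at least $|Y|/2$. Since $f\leq2\gamma j$ on $U_j$, we have
$|Y|\leq4\gamma(12|Y|/d+1)$, and hence $|Y|\leq8\gamma$.

Thus $X\triangle Y$ is a union of cosets of $H$, and is neither empty nor all of $G$. Its
stabiliser $G'$ is a proper subgroup containing $H$. For $s\notin G'$ we have
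$f(s)\geq|G'|-16\gamma\geq|G'|/2$. Therefore $|G'|\,|\Sigma\setminus G'|\leq2|\partial X|<2\gamma
d$, a contradiction. \qed

Let $\Omega=\cay(G,\Sigma)$ have valency $d$. A subgraph $\Omega'$, not necessarily spanning, is
{\em rich} if it has minimum degree at least $0.99d$ and, for each edge $e$ of $\Omega$, it
contains $e+v$ for at least $0.99d$ elements $v\in\Sigma$.

\begin{lemma}\label{rich}
Let $\Omega'$ be a rich subgraph of $\Omega$ and let $X'\subseteq V(\Omega')$. Then there is a set
$X\subseteq G$ with $X\cap V(\Omega')=X'$ such that at least $|\partial X|/25$ edges of $\Omega'$
leave $X'$. In particular, $\Omega'$ is connected if $\Omega$ is.
\end{lemma}

\proof Every vertex of $\Omega$ has at least $0.99d$ neighbours in $V(\Omega')$. Form $X$ by
placing each vertex outside $\Omega'$ on the same side as the majority of these neighbours. Let
$xy$ be an edge with $x\in X$ and $y\notin X$. Choose $v,w\in\Sigma$ at random and consider the
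walk
$$[x,\ x+v,\ x+v+w,\ y+v+w,\ y+w,\ y].$$
With probability at least $0.49$, the first edge either is in $\Omega'$ or does not cross the cut.
The same holds independently for the last edge. Each of the other three edges is in $\Omega'$ with
probability at least $0.99$. So with probability more than $1/5$, the walk leaves $X$ along an
edge of $\Omega'$. A given directed edge occupies a given one of the five positions for at most
$d^2$ choices of $(xy,v,w)$, and the result follows. \qed

\subsection{Proof of Lemma \ref{nottight}}

\begin{lemma}\label{inner}
There is a value $C=\poly$ such that the following holds. Let $B$ be a subgroup of $A$ containing
$S_0$, and suppose each proper subgroup $B'$ of $B$ with $|B'|\geq D/3$ satisfies
$|B'|\,|S_0\setminus B'|\geq CD/3$. Suppose we have carried out a family of tidy operations such
that
\begin{itemize}
\item[(1)] vertices at which different operations touch a block $\beta$ are at distance more than
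$5L$ in $\cay(A,\beta)$;
\item[(2)] each coset of $B$ is touched by at most $\sqrt L\,D$ operations, and each block is
touched at $o(D)$ of its vertices; and
\item[(3)] for each inner $2$-factor $c$, the crossings for $c$ connect the cosets of $B$.
\end{itemize}
Then every inner $2$-factor can be turned into a Hamilton cycle without changing the outer
colours.
\end{lemma}

\proof For each inner $2$-factor $c$, vertex $x$ and generator $u\in S_0\setminus W_c$, we define
an operation $\omega(c,x,u)$. If $u$ is in the same slab as $c$, then it lies in a different class
from $c$, and we switch on a square formed by $\{x,x+u\}$ and an edge of colour $c$. Otherwise we
hand the edges $\{x,x+s_c\}$ and $\{x+u,x+u+s_c\}$ to $c$, and complete an exchange on the square
they span. These two edges lie in different cosets of $W_c$, so handing them to $c$ affects
different lines. In both cases $\omega(c,x,u)$ is tidy, and is a crossing for $c$ between $x$ and
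$x+u$.

Say that two operations conflict if they touch a block at $r$-close vertices, where $r$ is as in
Lemma \ref{finish}. A given block is touched at a given vertex by $\poly D$ of these operations,
because either $c$ or $u$ must belong to the block. So each operation conflicts with at most $C'D$
others, for some $C'=\poly$. Put $C=1000C'$.

Fix a coset of $B$, and let $\Omega$ be the copy of $\cay(B,S_0)$ on it. Say that $u\in S_0$ is
{\em obstructed} at $x$ if $x$ is $(r+2)$-close, in the block of $u$, to a vertex at which an
earlier operation touches this block. Call $x$ {\em crowded} if more than $D/1000$ generators are
obstructed at it. By (2), there are at most $\poly\sqrt L$ crowded vertices in the coset.

For an inner $2$-factor $c$, define a subgraph $\Omega_c$ as follows. Its vertices are those $x$
such that $s_c$ is not obstructed at $x$ and neither $x$ nor $x+s_c$ is crowded. Two of its
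vertices $x$ and $x+u$ are joined if $u$ is obstructed at neither $x$ nor $x+s_c$ (it is enough
that this holds for one orientation of the edge). If also $u\notin W_c$, then $\omega(c,x,u)$
conflicts with no earlier operation. By (2), $\Omega_c$ is rich.

Each coset of $W_c$ contains a path on $L$ vertices in the block of $c$. By (1), at most one
earlier operation obstructs $s_c$ on this path, so the coset has at least $L/2$ vertices in
$\Omega_c$. We now apply Lemma \ref{rich}, and Lemma \ref{cuts} with $\gamma=120C'$. They show
that contracting the cosets of $W_c$ in $\Omega_c$ gives a $4C'D$-edge-connected multigraph. Each
of its edges corresponds to an operation.

Apply Lemma \ref{trees} to these multigraphs, for all $c$ and all cosets of $B$, and carry out the
selected operations. By (3), the crossings for $c$ now connect all the cosets of $W_c$. Lemma
\ref{finish} completes the proof. \qed

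\noindent{\bf Proof of Lemma \ref{nottight}}\quad Apply Lemma \ref{inner} with $B=A$, $S_0=S$ and
the empty family of operations. \qed

\section{The case of a tight subgroup}\label{sectight}

Here almost all of the edges between cosets of a tight subgroup may have to pass to the inner
colours. We first choose the squares through which they pass, keeping the outer colours nearly
connected. We then make the outer colours Hamilton cycles, share the squares among the inner
colours, and apply Lemma \ref{inner}.

\subsection{Preliminaries}

Let $B$ be a minimal tight subgroup, and put $N=|B|$ and $\kappa=|S\setminus B|$. Then $D/3\leq
N<CD$ and $1\leq\kappa<3C$. Each pair $\{t,-t\}$ of non-involutions outside $B$ gives an outer
colour. We pair off the involutions outside $B$ to give further outer colours. If one is left
over, it gives the perfect matching when $D$ is odd. When $D$ is even, we pair it with an
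involution in $B$, and call the resulting outer colour {\em mixed}.

Let $S_0$ be the set of the remaining generators. There are $a=\lfloor|S_0|/2\rfloor$ inner
$2$-factors, and $a\leq(N-1)/2$. If $B'$ is a proper subgroup of $B$ with $|B'|\geq D/3$, then
$j=|S\setminus B'|$ satisfies $|B'|j\geq CD>N\kappa$, so that $j\geq2\kappa+1$. Hence
$|S_0\setminus B'|\geq j-\kappa-1\geq j/3$, and the condition on subgroups in Lemma \ref{inner}
holds. In particular, $S_0$ generates $B$.

A {\em level} is an orbit, under translation by $B$, of edges of an outer colour. Its edges are
called {\em ports}. They have the form $\{x,x+t\}$, where $t$ is fixed and $x$ ranges over a coset
of $B$, and we refer to this port simply as $x$. The levels joining different cosets are the edges
of a connected $\kappa$-regular multigraph $Q$ on the cosets of $B$. For $y-x\in S_0$, we write
$xy$ for the square $(x,y,y+t,x+t)$ on the level, and we say that it belongs to the block of
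$y-x$. An exchange on this square replaces two ports, in the outer colour, by the two {\em inner
edges} of the square.

The levels of an outer $2$-factor $c$ fall into {\em bands}, one for each coset of the subgroup
generated by $B$ and the generators of $c$. If $c$ is not mixed, each band is a cycle in $Q$,
possibly of length $2$. A band of the mixed colour consists of one edge of $Q$ and two levels
lying inside its two cosets.

Fix a generator $s_c$ of $c$, choosing the involution in $B$ if $c$ is mixed. By starting at any
coset and repeatedly stepping to a band not yet visited, we obtain a tree $R_c$ in $Q$ containing
exactly one coset from each band of $c$. For each of these cosets, we call the level
$\{\{x,x+s_c\}\}$ with $x$ in the coset {\em free}. For the mixed colour, we call all the levels
inside cosets free. Deleting one edge from each of several edge-disjoint cycles does not
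disconnect $Q$, so $Q$ has a spanning tree $R$ with no free level.

We also give each inner $2$-factor $c$ a spanning tree $R_c$ of $Q$, and we call any $2$-factor
$c$ a {\em client} of the levels in $R_c$. If $\kappa\leq2$, then the trees of outer colours are
trivial, and we take $R_c=R$ for all inner $c$. If $\kappa\geq3$, then the ends of each level $f$
of $Q$ are joined by a path of at most three other levels, obtained from a second generator. A
digraph of maximum outdegree $3$ is $7$-colourable. So the levels can be split into seven sets
such that the path for $f$ always avoids the set containing $f$. For each of these sets, we give
$\kappa$ inner $2$-factors a spanning tree avoiding it, and we give $R$ to all the rest. In both
cases,
\begin{equation}\label{clients}
\mbox{every level has at most $a$ clients, and a free level has $O(1)$ clients.}
\end{equation}

A chosen square $xy$ on a level of $Q$ is called a {\em bridge}. To {\em route} it to a client
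$c$, put $h=s_c$ and proceed as follows. Hand the $h$-edges at $x$, $y$, $x+t$ and $y+t$ to $c$.
Complete exchanges on $(x,y,y+h,x+h)$ and on its translate by $t$, so that both inner edges of the
bridge receive colour $c$. Then switch on the bridge. This gives colour $c$ to the ports $x$ and
$y$, and its effect on the colour of the level is the same as that of an exchange on $xy$. If $c$
is an outer colour, it loses four ports from its free levels. On every chosen square that is not
routed, we carry out an exchange.

To keep operations apart, let $\Lambda_\beta$ be the set of sums of at most $10L$ elements of a
block $\beta$, so that $|\Lambda_\beta|=O(1)$. Each square we choose {\em marks} its vertices for
its block. A routing marks the vertices of its two extra squares for the block of the bridge, and
also for the block of the client if the client is inner. A vertex is {\em blocked} for $\beta$ if
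it differs from a mark for $\beta$ by an element of $\Lambda_\beta$. A square is {\em admissible}
if one of its ports has neither end blocked for its block. We choose only admissible squares, and
we route a bridge $xy$ in a block $\beta$ to $c$ only if the following hold.
\begin{itemize}
\item[(R1)] If $c$ is inner and lies in the block $\beta'$, then $y-x\notin\Lambda_{\beta'}$ and
no vertex of the bridge is blocked for $\beta'$.
\item[(R2)] Neither $x+s_c$ nor $x+t+s_c$ is blocked for $\beta$, except by marks of the bridge
itself.
\end{itemize}
These rules guarantee condition (1) of Lemma \ref{inner}. They also make routing tidy. Indeed, by
(R1) the four edges handed to an inner client are far apart in its block, and the two applications
of Lemma \ref{dock} for the bridge take place in disjoint sets of cosets. For the same reason, a
routing to an inner client is a crossing for it between $x$ and $x+t$.

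Until Section \ref{secroute}, we maintain the following bounds.
\begin{itemize}
\item[(I1)] Each coset of $B$ contains $O(D)$ marks.
\item[(I2)] Each vertex is blocked for $o(D)$ blocks, and each block has $o(D)$ blocked vertices
in each coset.
\item[(I3)] For each $h\in S$, only $o(D)$ bridges on each level fail (R2) when $s_c=h$.
\end{itemize}
Each of these counts is affected by $O(1)$ levels, and a single new square or routing changes it
by $O(1)$. So we may make $o(D)$ arbitrary choices at each level without further checking.

\subsection{Choosing the bridges}

\begin{lemma}\label{bridges}
Subject to (I1)--(I3), we can choose on each level that is not free a set of admissible bridges
with disjoint ports, such that
\begin{itemize}
\item[(1)] the number of bridges on the level is at least $a$, at least $(1-o(1))N/2$, and less
than $N/2$;
\item[(2)] each bridge $xy$ has $y-x\in\Lambda_\beta$ for at most $\sqrt D$ blocks $\beta$; and
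\item[(3)] after the exchanges, every cycle of an outer $2$-factor contains a port of a free
level, and each band carries $o(D)$ cycles.
\end{itemize}
\end{lemma}

\proof Let $S^\circ$ consist of the elements of $S_0$ that lie in $\Lambda_\beta$ for at most
$\sqrt D$ blocks. Then $|S_0\setminus S^\circ|=O(\sqrt D)$. We treat the levels one at a time. If
a band is a cycle in $Q$, we list its levels as $f_0,\ldots,f_{m-1}$, where $f_0$ is free and
$f_i$ joins the cosets $B_i$ and $B_{i+1}$ (with $B_m=B_0$), and we treat $f_1,\ldots,f_{m-1}$ in
this order.

When treating $f_i$, let $J$ be the matching on its ports in which two ports are paired if their
ends in $B_i$ are joined by a path of the current colour that uses no port of $f_0$ or $f_i$. For
the mixed colour and the perfect matching, let $J$ be empty. We extend $J$ to a graph $H$ as
follows. If $i=m-1\geq2$, we join two ports whose ends in $B_0$ are connected by a port of $f_0$,
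an inner edge of a bridge on $f_1$, and another port of $f_0$. If the band has only one level that
is not free, we join two ports whose ends are connected by a port of a free level. Thus $H$ has no
loops and has maximum degree at most $2$.

Sample each square $xy$ on the level with $y-x\in S^\circ$ independently with probability $p=(\log
D)^2/D$. With high probability, each port lies in $(1+o(1))p|S^\circ|$ sampled squares. Consider
the number of sampled squares of each of the following kinds.
\begin{itemize}
\item[(a)] Those that would block a given vertex, or that belong to a given block.
\item[(b)] For given $h\in S\cup\{0\}$, those whose translate by $h$ has a vertex that is blocked,
for the block of the square, by an existing mark or by another sampled square.
\item[(c)] For given ports $x$ and $y$, those $uv$ such that $u-x$ and $v-y$ are in the same
block.
\end{itemize}
By (I1), each number is bounded by a sum of indicator variables with total expectation $O((\log
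D)^4)$, in which each variable shares a square with only $O(1)$ others. We split the sum into
$O(1)$ independent families and apply Chernoff's inequality. With high probability, all these
numbers are at most $\sqrt D$. By (a) and (b), marking sampled squares preserves (I1)--(I3).

Put $g=\lfloor\log\log D\rfloor$. Call a sequence $x_1y_1,\ldots,x_jy_j$ of distinct sampled
squares {\em short} if $j\leq g$, each $y_ix_{i+1}$ is an edge of $H$, and $y_j$ is adjacent in
$H$ to an earlier port of the sequence. The expected number of short sequences is at most
$\sum_{j\leq g}N(2D)^{j-1}\cdot4j\cdot p^j=D^{o(1)}$. So we may assume there are at most $\sqrt D$
of them. Discard one square from each, and discard the squares counted in (b) for $h=0$.

By Vizing's theorem, the remaining squares include a matching $M$ of size $(1-o(1))N/2$, and they
are admissible in any order. Every closed walk alternating between $M$ and $H$ uses more than $g$
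members of $M$. Hence we can delete $o(N)$ members of $M$ so that $M\cup J$ is a union of paths
and $|M|<N/2$.

If $|M|<a$, then $|S^\circ|=(1-o(1))N$, and we enlarge $M$ as follows. At least three ports are
unmatched, so there are unmatched ports $x$ and $y$ in different paths of $M\cup J$. By (I2) and
(c), all but $o(N)$ members $uv$ of $M$ have the following properties. The squares $xu$, $xv$,
$yu$ and $yv$ exist, are admissible, and have generators in $S^\circ$. Moreover, $xu$ and $yv$ are
in different blocks, as are $xv$ and $yu$. We replace such a member $uv$ by one of these two
pairs. One of the two replacements keeps $M\cup J$ acyclic: if $uv$ is on the path from $x$ or
$y$, join that port to the further of $u$ and $v$. After $o(N)$ steps we have $|M|=a$. The error
terms in the size of $M$ depend only on (I1), so they do not accumulate from level to level. We
now have (1) and (2).

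For the mixed colour, every vertex lies in a port of a free level. For another outer $2$-factor,
suppose a cycle avoids $f_0$. Then it lies in $B_1\cup\cdots\cup B_{m-1}$. If $B_i$ is the last of
these cosets that it meets, then it gives a cycle of $M\cup J$ at $f_i$, which is impossible.

Finally, only $o(N)$ cycles in a band use a port of its first or last non-free level, or a bridge
added while enlarging the matching on its last level. Each other cycle gives a closed walk
alternating between $H$ and sampled bridges on the last level. So there are at most $N/g$ of them,
and (3) holds. \qed

\subsection{Completing the outer colours}

\begin{lemma}\label{outer}
With $o(D)$ further choices at each level, we can route a bridge to every outer client and to
every client of a free level, and turn every outer $2$-factor into a Hamilton cycle.
\end{lemma}

\proof Call a port of a free level {\em safe} if the two edges next to it in its cycle are inner
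edges of bridges. The ports preceding and following it on the cycle then belong to the same free
level. All but $o(D)$ ports of each free level are safe. In routing, we remove only safe ports
from free levels, and never two consecutive ones. Two ports of the same square cannot be
consecutive, as the edge between them would belong to two operations.

Each level has $O(1)$ clients of the kind in the statement, and we treat them in turn. On a level
that is not free, the client is outer. By (I3), only $o(D)$ of the bridges from Lemma
\ref{bridges} fail (R2) or would remove a forbidden port, so we can route one of the others. On a
free level we choose a new bridge. By (I2), only $o(D^2)$ of the squares on the level are
inadmissible, fail (R1) or (R2), or would remove a forbidden port. So again a choice exists.

These routings cut the cycles of each band in $O(1)$ places, and each resulting piece still
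contains a port of a free level. We now treat the free levels one at a time. For the current
level, consider the $o(D)$ cycles containing a remaining port of it. By (I2), the remaining ports
and the admissible squares between them form a rich subgraph of $\cay(B,S_0)$. (On a level inside
a coset, each port is represented by both its ends.) This stays true after $o(D)$ further
exchanges.

Suppose there are at least two of these cycles. If one of them has at most two remaining ports on
the level, then we merge it, by an admissible exchange, with a cycle having at least three. This
is possible because only $o(D)$ ports lie in cycles with at most two. If every cycle has at least
three, then Lemma \ref{rich} provides an admissible square joining two different cycles, and we
merge these. In both cases the merged cycle still has a port on the level. So after $o(D)$ steps
only one cycle is left.

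When all the free levels have been treated, the vertices of each band lie in one cycle. For the
mixed colour this uses an unmatched port between the two free levels of the band, which exists by
Lemma \ref{bridges}(1); the ports next to it are not safe, so no routing removes them. Finally,
the bridges routed to an outer $2$-factor $c$ give it edges joining its bands along the tree
$R_c$. Hence $c$ is a Hamilton cycle. \qed

\subsection{Proof of Lemma \ref{tight}}\label{secroute}

\noindent{\bf Proof of Lemma \ref{tight}}\quad Apply Lemmas \ref{bridges} and \ref{outer}. It
remains to route bridges to the inner clients of the levels that are not free, which does not
affect the outer colours. By (\ref{clients}), each such level has at least as many unrouted
bridges as remaining clients. Add dummy clients, which need no routing, and choose a random
bijection between bridges and clients independently on each level. Each bijection has at least
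$N/3$ pairs.

By Lemma \ref{bridges}(2) and (I2), each bridge fails (R1) or (R2) with $o(D)$ clients. By (I2)
and (I3), each client fails them with $o(D)$ bridges.

Say that two possible routings {\em collide} if a new mark of one blocks a new mark of the other,
for the same block. A given routing involves two blocks, and can collide only with routings on
$O(1)$ levels. In a colliding routing, either the client or the bridge is in one of these two
blocks. In the first case there are $O(1)$ choices for the client, and then $O(1)$ for the bridge.
In the second case there are $o(D)$ choices for the bridge, and then $O(1)$ for the client. So
each possible routing collides with $o(D)$ others.

Thus, for each bridge and each client, the probabilities of the failures and collisions involving
it sum to $o(1)$. By Theorem \ref{perms}, we can avoid them all. The resulting operations satisfy
condition (1) of Lemma \ref{inner}. Each coset is touched by at most $\kappa N+o(D)\leq\sqrt L\,D$
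operations. Routing adds $O(1)$ marks for each bridge and each client, so (I2) shows that
condition (2) holds. Condition (3) holds because each inner $2$-factor $c$ has a crossing on every
level of $R_c$. Lemma \ref{inner} now gives the required decomposition. \qed

\section{Completing the colours of a slab}\label{secslab}

This section and the next prove Lemma \ref{finish}. Here we deal with the slabs.

\subsection{Merging two cycles without side effects}

A {\em patch} is a copy of the grid on $\{-6,\ldots,7\}\times\{-5,\ldots,5\}$ in which the rows
have one colour, called red, and the columns have another, called green. {\em Gap $g$} lies
between columns $g$ and $g+1$.

\begin{lemma}\label{rows}
Suppose red is a Hamilton cycle and three consecutive rows of a patch are still red. There is a
side, left or right, such that red remains a Hamilton cycle if we switch on any square between the
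upper two rows and any square between the lower two rows lying on that side of it. In particular,
we can switch on one square in each of any two given gaps and keep red a Hamilton cycle.
\end{lemma}

\proof The effect on red depends only on which of the two squares is on the left. Switch on the
upper square in gap $0$. The two halves of the middle row are now either in different red cycles,
or in the same cycle with opposite directions. The lower row lies in one cycle and has one
direction. So on one side, a switch on a lower square either merges the two cycles, or involves
two edges of a single cycle that agree. \qed

\begin{lemma}\label{free}
Let $\Pi$ and $\Pi'$ be disjoint patches with the same colours, and suppose red and green are
Hamilton cycles. Let $e$ and $e'$ be the edges joining $(0,0)$ to $(1,0)$ in $\Pi$ and $\Pi'$.
Suppose they lie in a square $Z$ whose other two edges join corresponding vertices and belong to
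different cycles of a third colour, black. Then switches within the patches, together with one
switch on $Z$, merge these two black cycles and leave red and green as Hamilton cycles.
\end{lemma}

\proof Orient the green cycle. Say that a gap of a patch {\em agrees} if its two columns have the
same direction. We may reflect the patches in row $0$ or in gap $0$.

\noindent{\bf Case 1}\quad Suppose that some gap $g^*$ agrees, say in $\Pi$. Switch on $Z$. We are
finished unless red splits, in which case the two halves of row $0$ of $\Pi$ are in different red
cycles. We may assume that row $1$ and the right half of row $0$ are in different cycles. Then a
switch between rows $0$ and $1$ in any gap $g\geq1$ makes red a Hamilton cycle again. If one of
these gaps agrees, we use it and are finished.

Otherwise $g^*\leq0$, and we use gap $2$. Green splits and keeps its directions, and the two
halves of column $3$ are in different green cycles. One of these halves is in a different cycle
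from column $4$. Apply Lemma \ref{rows} to gaps $3$ and $g^*$, using rows $3,4,5$ or $-5,-4,-3$
according to which half this is. The switch in gap $3$ merges the green cycles and preserves their
directions. The switch in gap $g^*$ then leaves green a Hamilton cycle.

\noindent{\bf Case 2}\quad Suppose that no gap agrees in either patch. Then every switch on
columns of a patch preserves the directions of the other green edges. Let $R$ be either of the two
squares of $\Pi$ containing $e$. We claim that we can switch on $R$, and on at most three other
squares of $\Pi$ not containing $e$, so that red and green are again Hamilton cycles.

By reflection, we may assume that $R$ is between rows $0$ and $1$, and that Lemma \ref{rows}
allows us to combine it with any square on its right between rows $-1$ and $0$. Switch on $R$.
Green splits into two cycles, one containing each half of column $0$. Comparing with column $-1$,
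we see that row $4$ or row $-4$ meets both cycles. Call this row $\rho$.

Start in column $4$ between rows $-1$ and $0$, head away from $\rho$, and follow the green cycle
until it first meets $\rho$. Choose $g\in\{3,4\}$ so that this meeting is not in the column of gap
$g$ other than column $4$. Switch on the square in gap $g$ between rows $-1$ and $0$. Red is now a
Hamilton cycle, and green has one or three cycles.

Suppose it has three. We check that they all meet $\rho$. This is clear for the unchanged cycle,
and for the cycle containing the new edge nearer to $\rho$. If the third cycle avoided $\rho$,
then the walk above would have returned along the other column of gap $g$ and first met $\rho$
there, contrary to our choice. Since all three cycles meet $\rho$, there are two gaps in which
switches next to $\rho$ merge them into one. Lemma \ref{rows}, applied to $\rho$ and its two
neighbouring rows, allows us to make these switches and keep red a Hamilton cycle. This proves the
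claim.

Afterwards $e$ is green, and the two choices for $R$ give it opposite directions. Apply the claim
in $\Pi$. Then apply it in $\Pi'$, making the choice for which $e'$ agrees with $e$. A switch on
$Z$ now merges the black cycles and leaves green a Hamilton cycle. \qed

\subsection{Choosing where to switch}

A slab is {\em $r$-ready} in the current colouring if the following hold.
\begin{itemize}
\item[(A1)] The vertices at which it has been touched can be partitioned into sets of size at most
$50$ so that vertices in different sets are not $r$-close in the slab.
\item[(A2)] Every cycle in each of its colours contains an intact path of length $k^r$.
\item[(A3)] For each of its colours $c$, the cosets of $W_c$ are connected by edges of colour $c$
whose ends are touched vertices and are ends of intact paths of colour $c$ and length $k^r$.
\end{itemize}
A {\em site} for $c$ is a square that initially has two edges of colour $c$ and two edges of the
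partner class of $c$.

\begin{lemma}\label{sites}
For each $r'$ there is an $r\geq r'$, independent of $k$, such that the following holds in an
$r$-ready slab. We can choose sites for each colour $c$ which connect all the cycles of $c$, so
that no vertex of a chosen site is $r'$-close to a touched vertex or to a vertex of another chosen
site.
\end{lemma}

\proof Call a site {\em usable} if none of its vertices is $r'$-close to a touched vertex. Each
site is $r'$-close to at most $\Delta=\poly$ others. Put $m=4\Delta$. By Lemma \ref{trees}, it is
enough to show that if the cycles of $c$ are divided into two nonempty sides, then at least $m$
usable sites join the sides. Suppose this fails.

Let $j$ be a constant that is large in terms of $r'$, and put $r=2r'+j+4$. For a vertex $x$, let
$I_x$ be the path of length $k^j$ centred at $x$ in a line of $c$. For a colour $c'$ of the
partner class, the {\em $c'$-translates} of a subpath of $I_x$ are obtained by moving it at most
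$60$ steps along lines of $c'$. They are distinct rows of a grid.

By (A1), at most $50$ touched vertices are $r'$-close to the translates of $I_x$, taken over all
$c'$. Each of them is $(r'+1)$-close to $\poly$ vertices of $I_x$. So if $j$ is large, then $I_x$
has a subpath $I'$ of length $m$ such that no touched vertex is $r'$-close to any translate of
$I'$. Consecutive translates of $I'$ are joined by $m$ usable sites. Hence all the translates of
$I'$ are on the same side. It follows that every translate of $I_x$ with no touched vertex is on
this side, and so is $I_x$ if it is intact. We call it the side of $x$.

Suppose $x$ and $y$ are adjacent in the initial colour $c$, or in a colour $c'$ of the partner
class (in the former case choose any $c'$). The $c'$-translates of $I_x$ and $I_y$ together
contain at most $50$ touched vertices. So some untouched translate of $I_x$ meets an untouched
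translate of $I_y$, and $x$ and $y$ have the same side. By (S2), all the intact paths of colour
$c$ and length $k^j$ in a coset of $W_c$ are on the same side. By (A3), this side is the same for
all cosets. By (A2), the other side is empty, which is a contradiction. \qed

\begin{lemma}\label{slabfinish}
There is an absolute constant $r_1$ such that, if a slab is $r_1$-ready, then switches among its
colours turn all of them into Hamilton cycles.
\end{lemma}

\proof Let $r_2$ be given by Lemma \ref{sites} for $r'=6$, and let $r_1$ be given by it for
$r'=r_2$. Choose sites as in that lemma, and go through those for the colours $c$ of classes $1$
and $2$. Switch on a site whenever its two edges of colour $c$ are currently in different cycles.
The other colour involved always has class $3$. So the colours of classes $1$ and $2$ undergo only
merges, and they become Hamilton cycles.

The slab is now $r_2$-ready. Conditions (A1) and (A3) follow from the separation of the sites. For
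(A2), a cycle that has changed passes through a vertex of a site, and this vertex is an end of an
intact path of length $k^{r_2}$ in the cycle.

Apply Lemma \ref{sites} again, and go through the sites for the colours $c$ of class $3$. At such
a site, let black be $c$, let red be the colour of class $1$ in the site, and let green be a fixed
colour of class $2$. The grid on these three colours provides the two patches required in Lemma
\ref{free}. They are untouched, and they are disjoint from the patches at other sites. Whenever
the two black edges are in different cycles, we merge these cycles using Lemma \ref{free}. The
colours of classes $1$ and $2$ remain Hamilton cycles, and those of class $3$ become Hamilton
cycles. \qed

\section{Completing the exceptional colours}\label{secexc}

An exceptional colour may consist of triangles, in which case most of its edges have to be
replaced. We spread the necessary exchanges thinly over its private slabs.

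\medskip

\noindent{\bf Proof of Lemma \ref{finish}}\quad Let $c$ be an exceptional colour, let $F$ be the
subgroup generated by its generators, and let $q=|F|$ be the length of its lines. Put $q_0=10^4$.
Call $c$ {\em short} if $q\leq q_0$ and {\em long} otherwise.

If a single switch removes two edges from one line, then these edges differ by a rotation of the
line. So they agree, and the vertices of the line remain in one cycle. Hence (T3) and the
separation of the operations give the following. If $c$ is short, then the vertices of each line
lie in one cycle, and each line has lost at most two edges (at most one if $q=3$). If $c$ is long,
then each cycle contains an intact path of length at least $q_0/3$.

We work in one coset of $W_c$ at a time. If $c$ is short, the {\em nodes} are the lines, which we
identify with the elements of $G=W_c/F$. If $c$ is long, the nodes are the edges $\{x,x+s_c\}$,
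which we identify with the elements of $G=W_c$. Let $\Sigma$ consist of the nonzero images in $G$
of the generators of the private slabs, together with $\pm s_c$ if $c$ is long. Let
$\Omega=\cay(G,\Sigma)$ and $d=|\Sigma|$, so that $K/q_0-1\leq d\leq6kK+2$. A node is {\em
damaged} if it is a line that has lost an edge, or an edge that is not in an intact path of length
at least $q_0/3$.

The edges of $\Omega$ that come from private slabs are called {\em links}. For each link, fix a
generator of a private slab that translates one of its nodes to the other. The link then
corresponds to $q$ squares if $c$ is short, and to one square if $c$ is long. Each of these
squares contains one edge from each node. Two links {\em clash} if they use the same slab and have
vertices that are $(r_1+2)$-close in it. A link is {\em spoilt} if it has a vertex that is
$(r_1+2)$-close, in its slab, to a vertex at which an operation touches that slab.

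There is a bound $P=\poly$, independent of $K$, on the number of links that clash with a given
link or are spoilt by a given operation. Choose $K=\poly$ so that $d\geq P^{20}$, where we may
assume $P\geq k$. Choose the constant $r\geq r_1$ so large that the damaged nodes and spoilt links
in any ball of radius $q_0$ in $\Omega$ are all due to one operation.

We first group the nodes into {\em cells}, each containing at least $q_0/3$ {\em good} nodes. If
$c$ is long, the cells are the intact lines and the maximal intact paths of length at least
$q_0/3$, and the good nodes are the undamaged nodes.

Now suppose $c$ is short, and put $\eta=10^{-3}$, $p=\eta/(P+1)$ and $\mu=pd/q_0$. Make the
following random choices independently. Give each node a uniformly random {\em layer} in
$\Z_{q_0}$, declare each node {\em double} with probability $\eta$, and {\em allow} each link with
probability $p$. Call a link {\em reserved} if it is allowed or clashes with an allowed link. We
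require the following.
\begin{itemize}
\item Each node has at most $(1+\eta/10)\mu$ allowed links to the previous layer. It has at least
$(1+\eta/2)\mu$ allowed links to the next layer, when those to double nodes are counted twice.
\item At most $4\eta d$ links at each node are reserved or lead to a double node.
\item For each link $e$, at most $4\eta d$ of the links $e+v$ with $v\in\Sigma$ are reserved or
have a double end.
\end{itemize}
Once the layer of the node in question is fixed, each count depends on at most $4Pd$ choices, and
each choice changes it by at most $2P$. By McDiarmid's inequality, each requirement fails with
probability at most $\exp(-d/P^6)$. Each is independent of all but $d^6$ others, so by the Local
Lemma they can all be met.

Give no {\em slot} to a damaged node, two slots to an undamaged double node, and one slot to every
other node. An {\em option} for a node is an allowed unspoilt link to the next layer, together
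with a slot at its far end. Two options for different nodes are adjacent if they use the same
slot, or their links clash, or they lead from two damaged nodes to the same node. Each node has at
least $(1+\eta/3)\mu$ options. Each option is adjacent to at most $(1+\eta/5)\mu$ others, of which
at most $10P$ belong to any one node. By Theorem \ref{transversal}, we can select pairwise
non-adjacent options, one for each node.

The selected links form a graph of maximum degree at most $3$, and its components are the cells.
Each damaged node has degree $1$, and no node has two damaged neighbours. Each cell has as many
links as nodes, so at most half of its nodes have degree $3$. It contains a cycle passing through
all the layers, so it has at least $q_0$ nodes. An operation damages at most four nodes, and so by
the choice of $r$ at most a tenth of the nodes in a cell are damaged. Call a node good if it is
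undamaged and has degree at most $2$. Each cell then has at least $q_0/3$ good nodes, and every
node that is not good is damaged or double.

We return to the general case. Let $\Omega'$ be obtained from $\Omega$ by deleting the nodes that
are not good and the links that are spoilt or reserved. (No links are reserved if $c$ is long.)
Then $\Omega'$ is rich. Also, $\Omega$ satisfies the hypothesis of Lemma \ref{cuts} with
$\gamma=300$. To see this, let $G'$ be a proper subgroup with $|G'|\geq d/2$. Either
$|\Sigma\setminus G'|\geq1200$, or $G'$ contains the image of a whole private slab, in which case
$|G'|\geq L/q_0\geq600d$.

By Lemmas \ref{cuts} and \ref{rich}, contracting the cells in $\Omega'$ gives a
$12d$-edge-connected multigraph. Its edges are links, because an edge of $\Omega'$ with difference
$s_c$ lies within a cell. Say that two links conflict if they clash or share a node, so that each
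conflicts with at most $3d$ others. By Lemma \ref{trees}, we can connect the cells by links of
$\Omega'$, no two of which conflict.

We now choose a square for each link, using each edge of colour $c$ at most once. If $c$ is long,
there is nothing to choose. If $c$ is short, take a spanning tree of all the selected links, root
it at an undamaged node, and work outwards. The tree has maximum degree at most $3$, and damaged
nodes are leaves. At an undamaged node, at least $q-1$ edges are available for the links to its
children. At most one child is damaged, and it rules out at most $q-2$ of these edges. So we can
treat that child first and the others afterwards.

Go through the chosen squares, and carry out an exchange whenever the two edges of colour $c$ are
in different cycles. The colour $c$ undergoes only merges, so afterwards all the cells in the
coset lie in one cycle. Do this in every coset of $W_c$. Every cycle of $c$ contains a line's
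vertex set if $c$ is short, or a cell if $c$ is long, and the crossings for $c$ join cells in
different cosets. Since the crossings connect the cosets, $c$ is now a Hamilton cycle. We treat
all the exceptional colours in this way. Each uses only its own private slabs.

It remains to check that every slab is $r_1$-ready. The original operations and the new exchanges
are tidy, and no two of them touch a slab at $r_1$-close vertices. This gives (A1), and the
crossings give (A3). For (A2), consider a cycle in a colour of the slab. If it contains new edges
from two different operations, then it contains an intact path between two operations, and this
path has length more than $k^{r_1}$. Otherwise it is a line, or is a cycle produced by a single
operation, and (T2) applies. Lemma \ref{slabfinish} now turns the colours of every slab into
Hamilton cycles, without affecting any other colour. \qed

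\end{document}
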